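\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\tr}{tr}

\title[Variational estimates for orthonormal systems]{Sharp variational and bilinear estimates for orthonormal systems of Schr\"odinger solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Carleson's convergence problem for infinitely many fermions in $\R^n$, $n\geq2$. For occupation numbers in $\ell^\beta$, $4/3\leq\beta\leq2$, we show that the critical Sobolev exponent is $\frac14+\frac{n-1}{2\beta'}$, and we find the critical exponent for the $r$-variation for every $r\geq2$. We also extend Tao's bilinear restriction theorem for the paraboloid to orthonormal systems, with the optimal summability exponent. Both results come from a new Schatten-class inequality for transversal waves.
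\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$, and write
$$
Ef(x,t)=\int_{\R^n}e^{i(x\cdot\xi-t|\xi|^2)}f(\xi)\,d\xi,
\qquad e^{it\Delta}f=(2\pi)^{-n}E\widehat f .
$$
A state of free fermions is given by an orthonormal system $(f_j)$ in $H^s(\R^n)$ and occupation numbers $\lambda_j\geq0$. Its evolution and its density are
$$
\bu(x,t)=\bigl(\lambda_j^{1/2}e^{it\Delta}f_j(x)\bigr)_j,\qquad
\rho(x,t)=|\bu(x,t)|^2=\sum_j\lambda_j|e^{it\Delta}f_j(x)|^2 .
$$
For a function $F$ from an interval $I$ to $\ell^2$, put
$$
V^r_IF=\sup_{t_0<\dots<t_J}\Bigl(\sum_{k=1}^J|F(t_k)-F(t_{k-1})|^r\Bigr)^{1/r},
\qquad V_I^\infty F=2\sup_I|F|.
$$
We ask when
\begin{equation}\label{main}
\bigl\|V^r_{[0,1]}\bu\bigr\|_{L^2(B^n(0,1))}^2\lesssim\|\lambda\|_{\ell^\beta}
\end{equation}
holds for all such systems. For $\beta=1$ this is the problem for a single solution. For $\beta>1$ the number of particles $\sum\lambda_j$ may be infinite, and orthogonality has to be used. Let $q_n=2(n+1)/(n-1)$ and
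$$
s(\beta,r)=\frac12\max\Bigl\{\frac12+\frac1r+\frac{n-1}{\beta'},\ \
\frac2r+\frac n{\beta'},\ \ \frac4r-1+\frac{n+1}{\beta'}\Bigr\}.
$$

\begin{theorem}\label{th1}
Let $n\geq2$, $1\leq\beta\leq2$ and $2\leq r\leq\infty$, and suppose that
\begin{equation}\label{range}
\frac4{\beta'}+\frac{q_n}r\geq1 .
\end{equation}
Then \eqref{main} holds if $s>s(\beta,r)$ and fails if $s<s(\beta,r)$.
\end{theorem}

Condition \eqref{range} allows every $r$ when $\beta\geq4/3$, and every $\beta$ when $r\leq q_n$. The case $r=\infty$ concerns pointwise convergence.

\begin{theorem}\label{th2}
Let $n\geq2$.
\begin{enumerate}[(i)]
\item Let $4/3\leq\beta\leq2$ and $s>\frac14+\frac{n-1}{2\beta'}$. For every orthonormal system in $H^s$ and every $\lambda\in\ell^\beta$, we have $\rho(x,t)\to\rho(x,0)$ as $t\downarrow0$ for almost every $x$.
\item Let $1\leq\beta\leq2$ and
\begin{equation}\label{lower}
s<\max_{1\leq m\leq n}\Bigl\{\frac m{2(m+1)}+\frac{n-m}{2\beta'}\Bigr\}.
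\end{equation}
There are an orthonormal system in $H^s$ and $\lambda\in\ell^\beta$ such that $\limsup_{t\downarrow0}\rho(x,t)=\infty$ on a set of positive measure.
\end{enumerate}
\end{theorem}

The term $m=1$ in \eqref{lower} shows that (i) is sharp up to the endpoint. Our second main result is a bilinear estimate. We write $E_U$ for the restriction of $E$ to $L^2(U)$.

\begin{theorem}\label{th3}
Let $n\geq2$, let $U_1,U_2\subset\R^n$ be disjoint compact sets with nonempty interiors, and let $\frac{n+3}{n+1}<p\leq2$. The inequality
\begin{equation}\label{bil}
\Bigl\|\sum_j\lambda_j\,\overline{Ef_j}\,Eg_j\Bigr\|_{L^p(\R^{n+1})}\lesssim\|\lambda\|_{\ell^\beta}
\end{equation}
holds for all orthonormal systems $(f_j)\subset L^2(U_1)$ and $(g_j)\subset L^2(U_2)$ if and only if
\begin{equation}\label{bilcond}
\frac{n-1}{\beta'}\leq\frac{n+1}{p'}-1 .
\end{equation}
At $p=\frac{n+3}{n+1}$ and $\beta=\frac{n+3}{n+2}$, it holds with $L^{p,\infty}$ and $\ell^{\beta,1}$ in place of $L^p$ and $\ell^\beta$.
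\end{theorem}

The case $\beta=1$ is Tao's theorem \cite{Tao}, which we reprove along the way. For $p<\frac{n+3}{n+1}$ the inequality is false even for one pair of functions. The method behind all three theorems is summarized by the next inequality, in which $\Sch^q$ is the Schatten class and $w$ acts by multiplication.

\begin{theorem}\label{th4}
Let $n\geq2$ and let $U_1,U_2\subset\R^n$ be disjoint compact sets. For $w\in L^2(\R^{n+1})$,
\begin{equation}\label{key}
\|E_{U_1}^*\,w\,E_{U_2}\|_{\Sch^4}^4\lesssim
\iint\frac{|w(z)|^2|w(z')|^2}{(1+|z-z'|)^{n-1}}\,dz\,dz' .
\end{equation}
\end{theorem}

\begin{remark}
The case $\beta=2$ of Theorem \ref{th2}(i) is an elementary Hilbert--Schmidt estimate. Interpolating it with the Du--Zhang theorem gives the condition $s>\frac n8+\frac n{4(n+1)}$ at $\beta=4/3$, while the true threshold is $\frac{n+1}8$. In the plane these numbers are $5/12$ and $3/8$. Thus Lee's exponent $3/8$ \cite{Lee}, which is not optimal for one particle, is optimal for $\beta=4/3$.
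\end{remark}

\begin{remark}
We do not settle the endpoint $s=s(\beta,r)$, or the range in which \eqref{range} fails. In particular, the convergence problem remains open for $1<\beta<4/3$. The formula in Theorem \ref{th2}(i) cannot continue below $\beta=6/5$, where the term $m=2$ in \eqref{lower} takes over. We expect the right side of \eqref{lower} to be the threshold for all $1\leq\beta\leq2$.
\end{remark}

For one particle the convergence problem goes back to Carleson \cite{C}. In one dimension the threshold is $1/4$ \cite{C,DK}. In general it is $n/(2(n+1))$, by Bourgain's example \cite{B} and the theorems of Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ}. Convergence at the endpoint has been announced in \cite{OA}. Chen and Tang \cite{CT2,CT} obtained sharp $r$-variation estimates. The case $\beta=1$ of Theorem \ref{th1} is the local form of their $L^2$ estimate, and it is an input here.

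Estimates for orthonormal systems of solutions were introduced by Frank, Lewin, Lieb and Seiringer \cite{FLLS}. Frank and Sabin \cite{FS} proved the sharp orthonormal form of the Stein--Tomas theorem and formulated the duality with Schatten classes that we use. Bez, Lee and Nakamura \cite{BLN} began the study of Carleson's problem for infinitely many particles, and proved convergence on the line for $s=1/4$ and $\beta<2$. Further maximal estimates are in \cite{BKS}, and the periodic problem is considered in \cite{BC}. To our knowledge, no sharp threshold was known for $n\geq2$ and $1<\beta<2$.

Bilinear restriction theory in the sharp range is due to Wolff \cite{W} for the cone and Tao \cite{Tao} for the paraboloid; for the endpoint see \cite{JL}. Their proofs prune the wave packets of two given functions and induct on the scale. We work with the operator $E_{U_1}^*wE_{U_2}$ itself, so that all its singular values are controlled at once. We know of no earlier Schatten-class version of their theorems. The argument has four parts.

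\begin{enumerate}[(1)]
\item The fourth power of the $\Sch^4$ norm is a trace, and expands as a sum over closed quadrilaterals of wave packets. Traces of powers are used in \cite{FLLS}, and by Guth and Maynard \cite{GM} for large values of Dirichlet polynomials.
\item We apply Cauchy--Schwarz to \emph{opposite} vertices. If a quadrilateral has two distant ends, then the positions and frequency jumps at two opposite vertices determine it. This is Lemma \ref{twoends}. The separation of the two ends, and the hyperplane constraint on frequencies, are ideas from \cite{W,Tao}.
\item Summing over distances gives Theorem \ref{th4}. Splitting a Gram matrix into a bounded part and a Hilbert--Schmidt part gives Theorem \ref{th3}.
\item An angular decomposition, as in \cite{TVV,Lee}, turns Theorem \ref{th4} into a maximal estimate at $\beta=4/3$. Interpolation then gives Theorem \ref{th1}.
\end{enumerate}

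Section \ref{pre} fixes notation. Section \ref{schatten} proves Theorem \ref{th4} and the estimates in Theorem \ref{th3}. Section \ref{local} contains the frequency-localized estimates, which are summed in Section \ref{suff}. The examples are in Section \ref{nec}.

\section{Preliminaries}\label{pre}

We write $z=(x,t)$, $B_R=B^n(0,R)$ and $\mathbb A=\{1/2\leq|\xi|\leq2\}$. The singular values of an operator $A$ are $s_1(A)\geq s_2(A)\geq\cdots$. We use the standard interpolation theorems for Schatten classes and Lebesgue spaces without comment. For a finite-rank operator $\gamma$ on $L^2(\mathbb A)$ with kernel $\gamma(\xi,\eta)$, let
$$
\rho_\gamma(x,t)=\iint e^{i(x\cdot(\xi-\eta)-t(|\xi|^2-|\eta|^2))}\gamma(\xi,\eta)\,d\xi\,d\eta .
$$
If $\gamma=\sum\lambda_jf_j\otimes\overline{f_j}$, then $\rho_\gamma=\sum\lambda_j|Ef_j|^2$. In general $\int w\rho_\gamma=\tr(\gamma E^*wE)$, and $E^*wE$ has kernel
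$$
\widehat w(\zeta(\xi,\eta)),\qquad \zeta(\xi,\eta)=(\xi-\eta,\ |\eta|^2-|\xi|^2).
$$

\begin{lemma}\label{elem}
\begin{enumerate}[(i)]
\item If $F\in C^1([0,T];\ell^2)$, $T\geq1$ and $1\leq r\leq\infty$, then
$$\sup|F|+V^r_{[0,T]}F\lesssim\|F\|_{L^r(0,T)}+\|F'\|_{L^r(0,T)}.$$
\item If $f\in L^2(\mathbb A)$, then $\|Ef\|^2_{L^2(B_R\times\R)}\lesssim R\|f\|_2^2$.
\item For $C\geq1$ and $\theta>0$,
$$
\iint_{|\xi|,|\eta|\leq C,\ |\xi-\eta|\geq\theta}|\widehat w(\zeta(\xi,\eta))|^2\,d\xi\,d\eta\lesssim_C\theta^{-1}\|w\|_2^2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), divide $[0,T]$ into intervals $I$ of length about $1$. Increments inside one $I$ are controlled by $\int_I|F'|$. The others are controlled by $\sup_I|F|\lesssim\int_I(|F|+|F'|)$, and each $I$ occurs in at most two of them.

Part (ii) is the local smoothing estimate. Divide $\mathbb A$ into pieces on which some $|\xi_k|\gtrsim1$ has constant sign, and apply Plancherel's theorem on the hyperplanes $x_k=\text{const}$.

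For (iii), fix $\sigma=\xi-\eta$. The last coordinate of $\zeta$ is an affine function of $\eta$ with gradient $-2\sigma$, so it maps Lebesgue measure on $B_C$ to a measure of density $O(1/\theta)$. Now use Plancherel's theorem.
\end{proof}

The following consequence of the fractal estimate of Du and Zhang \cite[Corollary 1.7]{DZ} is proved in \cite[Section 3]{CT} for $n\geq3$ and in \cite[Section 3]{CT2} for $n=2$. It is stated there for the local $L^2$ norms on unit cubes, which control the norm below by the reproducing formula given there. We need it only when $\beta<4/3$.

\begin{lemma}\label{DZCT}
If $f$ is supported in $\{1/4\leq|\xi|\leq4\}$ and $R\geq1$, then
$$
\|Ef\|_{L^2(B_R;L^{q_n}(-R,R))}\lesssim_\varepsilon R^{\frac n{2(n+1)}+\varepsilon}\|f\|_2 .
$$
\end{lemma}

\subsection*{Whitney decompositions}
Let $M$ be a large dimensional constant. A tuple of dyadic cubes of side $\ell$ is \emph{close} if the distances between their centers are at most $M\ell$. The parents of a close tuple are close. A \emph{Whitney tuple} is a tuple that is not close, but whose parents are close. The greatest distance between its centers lies in $(M\ell,3M\ell]$. Each cube belongs to $O(1)$ close or Whitney tuples with a given number of entries.

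\subsection*{A model operator}
Fix smooth functions $\chi_1,\chi_2$ with values in $[0,1]$, supported in $B^n(e_1,\frac1{10})$ and $B^n(-e_1,\frac1{10})$, and equal to $1$ on the concentric balls of radius $\frac1{20}$. Put
$$
E_jf=E(\chi_jf),\qquad A(w)=E_1^*\,w\,E_2 .
$$
Lemma \ref{elem}(iii) and conservation of mass give
\begin{equation}\label{trivial}
\|A(w)\|_{\Sch^2}\lesssim\|w\|_2,\qquad
\|A(w1_Q)\|_{\Sch^\infty}\lesssim\ell\,\|w\|_\infty\quad\text{if $Q$ is a cube of side $\ell$.}
\end{equation}

Suppose that $\tau$ and $\tau'$ lie in the balls of radius $\vartheta/20$ about $\xi_0\pm\vartheta Oe_1$, where $O$ is a rotation. After the substitution $\xi\mapsto\xi_0+\vartheta O\xi$, the operator $E_\tau^*wE_{\tau'}$ is $A(\widetilde w)$ composed on each side with a projection, where
\begin{equation}\label{rescale}
\widetilde w\bigl(\vartheta O^{-1}(x-2t\xi_0),\,\vartheta^2t\bigr)=\vartheta^{-2}w(x,t).
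\end{equation}
A product $U_1\times U_2$ of disjoint compact sets is a finite disjoint union of such products $\tau\times\tau'$. So the estimates in Theorems \ref{th3} and \ref{th4} need only be proved for $A(w)$.

\section{Schatten estimates for transversal waves}\label{schatten}

\begin{lemma}\label{twoends}
There is $c>0$ with the following property. Let $R\geq1$, and let $w,w'\in L^2$ be supported in two balls of radius $cR$ whose centers are at distance $R$. Then
$$
\|A(w)A(w')^*\|_{\Sch^2}+\|A(w)^*A(w')\|_{\Sch^2}\lesssim R^{-\frac{n-1}2}\|w\|_2\|w'\|_2 .
$$
\end{lemma}

\begin{proof}
The argument is symmetric in the two caps, so we treat only the first term. By \eqref{trivial} we may assume that $R$ is large in terms of $c$. By translation we may assume that both balls lie in $|z|\leq2R$. Put $\delta=R^{-1/2}$.

\medskip\noindent\textbf{Step 1: Wave packets.}
Choose a real $g\in C_c^\infty([-1,1]^n)$ with $\sum_{k\in\Z^n}g(\cdot-k)^2=1$. For $T=(y,\xi)\in\delta^{-1}\Z^n\times\delta\Z^n$, let
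$$
\varphi_T(\eta)=(2\pi\delta)^{-n/2}g\bigl((\eta-\xi)/\delta\bigr)e^{-iy\cdot\eta}.
$$
These functions form a Parseval frame of $L^2(\R^n)$. Let $\mathbb T_j$ be the set of $T$ with $\chi_j\varphi_T\neq0$. Integration by parts shows that, for $|t|\leq3R$ and every $N$,
$$
E_j\varphi_T=\delta^{n/2}e^{i((x-y)\cdot\xi-t|\xi|^2)}b_T,\qquad
|\partial^\alpha b_T(x,t)|\lesssim_{\alpha,N}\delta^{|\alpha|}(1+\delta|x-y-2t\xi|)^{-N}.
$$

A \emph{cell} for $w$ is a pair $\pi=(Q,\zeta)$, where $Q$ is a lattice cube of side $\delta^{-1}$ meeting the support of $w$, and $\zeta\in\delta\Z^{n+1}$. Put $a(\pi)=\delta^n|\widehat{w1_Q}(\zeta)|$. Fourier series on the cube of side $2\pi/\delta$ concentric with $Q$ give
\begin{equation}\label{cells}
\sum_\pi a(\pi)^2\lesssim\delta^{n-1}\|w\|_2^2 .
\end{equation}
If $(x,t)$ is the center of $Q$ and $T_j=(y_j,\xi_j)\in\mathbb T_j$, let
$$
d(\pi;T_1,T_2)=1+\delta|x-y_1-2t\xi_1|+\delta|x-y_2-2t\xi_2|+\delta^{-1}|\zeta-\zeta(\xi_1,\xi_2)| .
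$$
The matrix entry of $A(w)$ at $(T_1,T_2)$ is $\int w\,E_2\varphi_{T_2}\overline{E_1\varphi_{T_1}}$. In the part of this integral over $Q$, multiply $b_{T_2}\overline{b_{T_1}}$ by a smooth cutoff adapted to $Q$, and use Parseval's identity on the larger cube. This gives
\begin{equation}\label{entry}
|\langle A(w)\varphi_{T_2},\varphi_{T_1}\rangle|\lesssim_N\sum_\pi a(\pi)\,d(\pi;T_1,T_2)^{-N}.
\end{equation}
Define cells for $w'$, and numbers $a'(\pi)$, in the same way.

\medskip\noindent\textbf{Step 2: Opposite vertices.}
An \emph{$L$-quadrilateral} consists of $T_1,T_1'\in\mathbb T_1$ and $T_2,T_2'\in\mathbb T_2$, cells $\pi_1,\pi_4$ for $w$, and cells $\pi_2,\pi_3$ for $w'$, such that
$$
d(\pi_1;T_1,T_2),\quad d(\pi_2;T_1',T_2),\quad d(\pi_3;T_1',T_2'),\quad d(\pi_4;T_1,T_2')
$$
are all at most $L$. Expanding the Hilbert--Schmidt norm in the frame and using \eqref{entry}, we obtain
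$$
\|A(w)A(w')^*\|_{\Sch^2}^2\lesssim\sum_{L\geq1\text{ dyadic}}L^{-N}
\sum_{L\text{-quadrilaterals}}a(\pi_1)a'(\pi_2)a'(\pi_3)a(\pi_4).
$$
The last product is at most $a(\pi_1)^2a'(\pi_3)^2+a(\pi_4)^2a'(\pi_2)^2$. These two terms have equal sums, as one sees by exchanging $T_2$ and $T_2'$. We claim that
\begin{equation}\label{count}
\text{each pair $(\pi_1,\pi_3)$ occurs in $O(L^C)$ $L$-quadrilaterals,}
\end{equation}
where $C$ depends only on $n$. Given this, take $N>C$. By \eqref{cells}, the sum is $O(\delta^{2(n-1)}\|w\|_2^2\|w'\|_2^2)$, which proves the lemma.

\medskip\noindent\textbf{Step 3: Proof of \eqref{count}.}
Fix $\pi_1$ and $\pi_3$, and let $\xi_j,\xi_j'$ be the frequencies of $T_j,T_j'$. Suppose that $\xi_2$ and $\xi_2'$ are known. The frequencies of $\pi_1,\pi_3$ leave $O(L^n)$ choices for each of $\xi_1,\xi_1'$. Their cubes then leave $O(L^n)$ choices for the position of each tube. Since tubes of $\mathbb T_1$ and $\mathbb T_2$ are transversal, there are $O(L^{2n+2})$ choices for each of $\pi_2,\pi_4$. Hence it is enough to confine $\xi_2$ and $\xi_2'$ to balls of radius $O(\epsilon)$, where $\epsilon=L\delta$. This is trivial if $\epsilon>c$, so let $\epsilon\leq c$. The constants in the rest of this step do not depend on $c$.

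Let $(x_i,t_i)$ be the center of the cube of $\pi_i$. The cubes of $\pi_1$ and $\pi_2$ are near the axis of $T_2$, and those of $\pi_2$ and $\pi_3$ are near the axis of $T_1'$. Since $L/\delta=\epsilon R$, this means that
\begin{equation}\label{sides}
x_2-x_1=2(t_2-t_1)\xi_2+O(\epsilon R),\qquad x_2-x_3=2(t_2-t_3)\xi_1'+O(\epsilon R).
\end{equation}
The first two centers are at distance at least $R/2$, so $|t_2-t_1|\gtrsim R$. Also $|t_2-t_3|+|t_4-t_1|\lesssim cR$. Hence $|t_3-t_1|,|t_4-t_3|\gtrsim R$ if $c$ is small. The vector
$$
v=\frac{x_3-x_1}{2(t_3-t_1)}
$$
is bounded and depends only on $\pi_1,\pi_3$. Subtract the two equations in \eqref{sides}, and do the same at the vertex $\pi_4$. The result is
\begin{equation}\label{collinear}
\xi_2-v=\alpha(\xi_1'-v)+O(\epsilon),\qquad \xi_2'-v=\alpha'(\xi_1-v)+O(\epsilon),
\end{equation}
where
$$
\alpha=\frac{t_2-t_3}{t_2-t_1}=O(c),\qquad \alpha'=\frac{t_4-t_1}{t_4-t_3}=O(c).
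$$
Let $(\sigma,\omega)$ and $(\sigma',\omega')$ be the frequencies of $\pi_1$ and $\pi_3$. The definition of $d$ gives
\begin{equation}\label{hyper}
\xi_1=\xi_2+\sigma+O(\epsilon),\qquad 2\xi_2\cdot\sigma=-\omega-|\sigma|^2+O(\epsilon),
\end{equation}
and the same relations with primes. By \eqref{collinear}, $v=\xi_2+O(c)$. Thus $\sigma$, $\sigma'$, $\xi_1-v$ and $\xi_1'-v$ all lie in $B^n(2e_1,1/2)$, and their inner products are at least $1$.

Take a second $L$-quadrilateral with the same $\pi_1,\pi_3$, and mark its data with tildes. Put $D=\xi_2-\widetilde\xi_2$ and $D'=\xi_2'-\widetilde\xi_2'$. By \eqref{hyper}, $D\cdot\sigma=O(\epsilon)$ and $\xi_1'-\widetilde\xi_1'=D'+O(\epsilon)$. The first equation in \eqref{collinear} therefore gives
$$
D=(\alpha-\widetilde\alpha)(\widetilde\xi_1'-v)+\alpha D'+O(\epsilon).
$$
Taking the inner product with $\sigma$ shows that $|\alpha-\widetilde\alpha|\lesssim c|D'|+\epsilon$. It follows that $|D|\lesssim c|D'|+\epsilon$. In the same way $|D'|\lesssim c|D|+\epsilon$. For small $c$ we conclude that $|D|+|D'|\lesssim\epsilon$, which proves \eqref{count}.
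\end{proof}

For a cube $Q$ we write $w_Q=w1_Q$ and $A_Q=A(w_Q)$.

\begin{proof}[Proof of Theorem \ref{th4}]
By \eqref{trivial} we may assume that $w$ has compact support. The space $(\R^{n+1})^4$ is partitioned by the products of close quadruples of side $1$ and Whitney quadruples of side $\ell\geq1$. Accordingly,
$$
\|A(w)\|_{\Sch^4}^4=\sum\tr\bigl(A_{Q_1}A_{Q_2}^*A_{Q_3}A_{Q_4}^*\bigr).
$$
We show that a term of side $\ell$ satisfies
\begin{equation}\label{term}
\bigl|\tr\bigl(A_{Q_1}A_{Q_2}^*A_{Q_3}A_{Q_4}^*\bigr)\bigr|\lesssim\ell^{1-n}\prod_{i=1}^4\|w_{Q_i}\|_2 .
\end{equation}
For close quadruples of side $1$ this follows from \eqref{trivial}. For a Whitney quadruple, call an edge $Q_iQ_{i+1}$ of the cycle \emph{long} if its two centers are at distance at least $M^{1/2}\ell$. If $M$ is large, Lemma \ref{twoends} applies to each long edge, with $R\approx\ell$.

\medskip\noindent\textbf{Case 1: Two opposite edges are long.}
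By cyclicity, the trace is bounded by the product of the Hilbert--Schmidt norms belonging to these two edges. Lemma \ref{twoends} gives \eqref{term}.

\medskip\noindent\textbf{Case 2: Each pair of opposite edges contains a short one.}
Then two adjacent edges are short. Three centers lie within $2M^{1/2}\ell$ of each other, and the remaining cube $Q_i$ is at distance at least $M\ell/2$ from them. All differences between points of $Q_i$ and points of its two neighbors make an angle $O(M^{-1/2})$ with one direction.

The convolution kernel $K_j$ of $E_jE_j^*$ is $O(|z|^{-N})$ outside the cone $\{|x\mp2te_1|\leq|t|/2\}$, with the upper sign for $j=1$. These two closed cones meet only at the origin. For large $M$, the differences above therefore avoid one of them. One edge at $Q_i$ carries $K_1$ and the other carries $K_2$. So for one edge $QQ'$, the corresponding product $A_QA_{Q'}^*$ or $A_Q^*A_{Q'}$ has Hilbert--Schmidt norm
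$$
\lesssim\ell^{-N}\|w_Q\|_1\|w_{Q'}\|_1\leq\ell^{n+1-N}\|w_Q\|_2\|w_{Q'}\|_2 .
$$
Applying \eqref{trivial} to the other two factors gives \eqref{term}.

\medskip
Summing \eqref{term}, we obtain
\begin{equation}\label{dyadic}
\|A(w)\|_{\Sch^4}^4\lesssim\sum_{\ell\geq1\text{ dyadic}}\ell^{1-n}\sum_{Q\text{ of side }\ell}\|w_Q\|_2^4 .
\end{equation}
Since $n\geq2$, this is bounded by the right side of \eqref{key}.
\end{proof}

\begin{proof}[Proof of the estimates in Theorem \ref{th3}]
Let $X$ be bounded and $|w|\leq1_X$. We claim that
\begin{equation}\label{singular}
s_k(A(w))\lesssim|X|^{\frac2{n+3}}k^{-\frac1{n+3}}\qquad(k\geq1).
\end{equation}
If $k\geq|X|^2$, this follows from the bound $s_k\lesssim(|X|/k)^{1/2}$ given by \eqref{trivial}. Otherwise choose a dyadic $\ell\geq1$ with $\ell^{n+3}\approx|X|^2/k$. Let $Q,Q'$ run over the dyadic cubes of side $\ell$, and put
$$
G=\sum_QA_QA_Q^*,\qquad F=\sum_{(Q,Q')\text{ not close}}A_QA_{Q'}^* .
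$$
Each cube is close to $O(1)$ others, so $A(w)A(w)^*\leq CG+F$ as quadratic forms. Regroup $F$ into Whitney pairs of sides $\ell'\geq\ell$. Lemma \ref{twoends} gives
$$
\|F\|_{\Sch^2}\lesssim\sum_{\ell'\geq\ell}(\ell')^{-\frac{n-1}2}\|w\|_2^2\lesssim\ell^{-\frac{n-1}2}|X| .
$$

The operator $G$ has the same nonzero eigenvalues as the block Gram matrix $(A_Q^*A_{Q'})_{Q,Q'}$. By \eqref{trivial}, the close blocks form an operator of norm $O(\ell^2)$. By Lemma \ref{twoends}, the other blocks form an operator whose squared Hilbert--Schmidt norm is
$$
\lesssim\ell^{1-n}\sum_{Q,Q'}\|w_Q\|_2^2\|w_{Q'}\|_2^2\leq\ell^{1-n}|X|^2 .
$$
Weyl's inequalities now give
$$
s_{2k-1}(A(w))^2\leq Cs_k(G)+s_k(F)\lesssim\ell^2+k^{-1/2}\ell^{-\frac{n-1}2}|X|\lesssim\ell^2 ,
$$
and \eqref{singular} follows.

Thus $w\mapsto A(w)$ maps $L^{(n+3)/2,1}$ to $\Sch^{n+3,\infty}$. It also maps $L^2$ to $\Sch^2$. By real interpolation it maps $L^{p'}$ to $\Sch^{q,p'}$ when $2<p'<(n+3)/2$ and
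$$
\frac{n-1}q=\frac{n+1}{p'}-1 .
$$
Here $q\geq p'$, so $\Sch^{q,p'}\subset\Sch^q$. Finally, with $A=E_{U_1}^*wE_{U_2}$, von Neumann's trace inequality gives
$$
\Bigl|\int w\sum_j\lambda_j\overline{Ef_j}\,Eg_j\Bigr|=\Bigl|\sum_j\lambda_j\langle Ag_j,f_j\rangle\Bigr|\leq\sum_k\lambda_k^*\,s_k(A),
$$
where $\lambda^*$ is the decreasing rearrangement of $|\lambda|$. Duality gives \eqref{bil} under \eqref{bilcond}, and also the endpoint statement.
\end{proof}

\section{Local estimates for the density}\label{local}

In this section $R\geq2$, and $\gamma$ is a finite-rank operator on $L^2(\mathbb A)$, not necessarily positive. For dyadic $\theta$, write $\tau\sim\tau'$ if $(\tau,\tau')$ is a Whitney pair of cubes of side $\theta$ that meet $\mathbb A$. Such pairs exist only for $\theta\lesssim1$. Put
$$
\rho_\theta=\sum_{\tau\sim\tau'}\rho_{1_\tau\gamma1_{\tau'}},\qquad
T_\theta(w)=\sum_{\tau\sim\tau'}E_\tau^*\,w\,E_{\tau'} .
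$$
Then $\rho_\gamma=\sum_\theta\rho_\theta$ and $\int w\rho_\theta=\tr(\gamma T_\theta(w))$. The space--time Fourier transform of $\rho_\theta$ is supported in a ball of radius $O(\theta)$. By Bernstein's inequality in time,
\begin{equation}\label{bern}
\sup_t|\rho_\theta(x,t)|\lesssim\theta^{1/2}\|\rho_\theta(x,\cdot)\|_{L^2(\R)} .
\end{equation}

\begin{lemma}\label{angular}
For each $\theta$,
\begin{align}
\theta^{1/2}\|\rho_\theta\|_{L^1(B_R;L^2(\R))}&\lesssim R^{n/2}\min(1,\theta R)^{n/2}\|\gamma\|_{\Sch^2},\label{ang2}\\
\theta^{1/2}\|\rho_\theta\|_{L^1(B_R;L^2(\R))}&\lesssim R^{(n+1)/4}(\log R)^{1/4}\|\gamma\|_{\Sch^{4/3}} .\label{ang4}
\end{align}
\end{lemma}

\begin{proof}
Lemma \ref{elem}(iii) and duality give $\|\rho_\theta\|_{L^2(\R^{n+1})}\lesssim\theta^{-1/2}\|\gamma\|_{\Sch^2}$. This implies \eqref{ang2}, by Cauchy--Schwarz in $x$ when $\theta R\geq1$ and by Bernstein's inequality in $x$ when $\theta R<1$.

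For \eqref{ang4}, let $w$ be supported in $B_R\times\R$ with $\sup_x\|w(x,\cdot)\|_2\leq1$. By duality it suffices to prove that
\begin{equation}\label{dual}
\|T_\theta(w)\|_{\Sch^4}^4\lesssim\theta^{-2}R^{n+1}\log R .
\end{equation}
The pairs $\tau\sim\tau'$ can be divided into $O(1)$ families, in each of which the $\tau$ are distinct and the $\tau'$ are distinct. Hence
\begin{equation}\label{blocks}
\|T_\theta(w)\|_{\Sch^4}^4\lesssim\sum_{\tau\sim\tau'}\|E_\tau^*wE_{\tau'}\|_{\Sch^4}^4 .
\end{equation}

Fix a pair, and let $\xi_0$ be the midpoint of its centers. The set $\zeta(\tau\times\tau')$ lies in
$$
P_{\tau\tau'}=\{(\sigma,\omega):|\sigma|\approx\theta,\ |\omega+2\xi_0\cdot\sigma|\lesssim\theta^2\}.
$$
Choose $\psi$ with $\|\psi\|_1\lesssim1$, such that $\widehat\psi=1$ on $\zeta(\tau\times\tau')$ and $\widehat\psi$ is supported in a slightly larger set of the same form. Replacing $w$ by $w_{\tau\tau'}=w*\psi$ does not change $E_\tau^*wE_{\tau'}$. A given $(\sigma,\omega)$ lies in $O(\theta^{1-n})$ of these sets, because $\xi_0$ must be within $O(\theta)$ of a hyperplane. By Plancherel's theorem,
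\begin{equation}\label{overlap}
\sum_{\tau\sim\tau'}\|w_{\tau\tau'}\|_2^2\lesssim\theta^{1-n}\|w\|_2^2\lesssim\theta^{1-n}R^n .
\end{equation}

Let $\widetilde w$ be obtained from $w_{\tau\tau'}$ by \eqref{rescale}, with $\vartheta\approx\theta$. This change of variables multiplies squared $L^2$ norms by $\vartheta^{n-2}$. A cube $Q$ of side $\ell$ in the new variables corresponds to a box whose spatial projection lies within $O(\ell/\theta)$ of a line. On any translate of this box, the integral of $|w|^2$ is at most the measure of the part of the projection in $B_R$. That measure is $O(R\min(\ell/\theta,R)^{n-1})$. By Minkowski's inequality the same bound holds for $w_{\tau\tau'}$. Therefore
$$
\sum_{\ell\geq1\text{ dyadic}}\ell^{1-n}\sup_{Q\text{ of side }\ell}\|\widetilde w_Q\|_2^2
\lesssim\theta^{n-2}R\sum_{\ell\geq1\text{ dyadic}}\min\Bigl(\frac1\theta,\frac R\ell\Bigr)^{n-1}
\lesssim\theta^{-1}R\log R .
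$$
Now \eqref{dyadic} gives
$$
\|E_\tau^*wE_{\tau'}\|_{\Sch^4}^4\lesssim\theta^{n-2}\|w_{\tau\tau'}\|_2^2\cdot\theta^{-1}R\log R .
$$
Together with \eqref{blocks} and \eqref{overlap}, this proves \eqref{dual}.
\end{proof}

\begin{lemma}\label{mixed}
Let $(\beta,r)$ be as in Theorem \ref{th1}. For every $\varepsilon>0$,
\begin{equation}\label{mixedest}
\|\rho_\gamma\|_{L^1(B_R;L^{r/2}(0,R^2))}\lesssim_\varepsilon R^{2s(\beta,r)+\varepsilon}\|\gamma\|_{\Sch^\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Consider these six points:
$$
\begin{array}{c|cccccc}
&P_1&P_2&P_3&P_4&P_5&P_6\\ \hline
(1/\beta',1/r)&(\frac12,0)&(\frac14,0)&(\frac12,\frac14)&(\frac12,\frac12)&(0,\frac12)&(0,\frac1{q_n})\\[3pt]
2s(\beta,r)&\frac n2&\frac{n+1}4&\frac{n+1}2&\frac{n+3}2&1&\frac n{n+1}
\end{array}
$$
The range in Theorem \ref{th1} is the union of the quadrilateral $P_1P_2P_6P_5$ and the triangles $P_1P_5P_3$ and $P_3P_5P_4$. On these polygons $s(\beta,r)$ is given by the first, second and third terms in its definition, respectively. The map $\gamma\mapsto\rho_\gamma$ is linear. By complex interpolation, it suffices to treat the six points.

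At $P_1$, use \eqref{bern} and sum \eqref{ang2} over $\theta$. At $P_2$, use \eqref{bern}, then \eqref{ang4} for $\theta\geq R^{-2}$ and \eqref{ang2} for $\theta<R^{-2}$. This gives
$$
\Bigl\|\sup_t|\rho_\gamma|\Bigr\|_{L^1(B_R)}\lesssim R^{(n+1)/4}(\log R)^{5/4}\|\gamma\|_{\Sch^{4/3}} .
$$
At $P_3$, use \eqref{ang2} and
$$
\sum_\theta\theta^{-1/2}\min(1,\theta R)^{n/2}\lesssim R^{1/2}.
$$
The estimate at $P_4$ follows from the one at $P_3$ by Cauchy--Schwarz on $(0,R^2)$.

At $P_5$ and $P_6$ we have $\beta=1$, so it is enough to take $\rho_\gamma=|Ef|^2$. The estimate at $P_5$ is Lemma \ref{elem}(ii). For $P_6$ we localize in time, as in \cite{Lee}. Cover $(0,R^2)$ by $O(R)$ disjoint intervals $I$ of length $R$, and let $t_I\in I$. Let $\chi=1$ on $\mathbb A$ be smooth and supported in $\{1/4\leq|\xi|\leq4\}$. The kernel of $e^{it\Delta}\chi(D)$ decays rapidly for $|x|\geq10R$ and $|t|\leq R$. Hence on $B_R\times I$ we may replace $Ef(\cdot,t_I)$ by $\chi(D)(1_{B_{20R}}Ef(\cdot,t_I))$, with an error $O(R^{-N}\|f\|_2)$. Since $q_n\geq2$, Lemma \ref{DZCT} gives
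$$
\|Ef\|^2_{L^2(B_R;L^{q_n}(0,R^2))}\lesssim R^{\frac n{n+1}+\varepsilon}\sum_I\|Ef(\cdot,t_I)\|^2_{L^2(B_{20R})}+\|f\|_2^2 .
$$
Average each $t_I$ over $I$. By Lemma \ref{elem}(ii), the sum becomes $O(\|f\|_2^2)$.
\end{proof}

\section{Proof of the sufficiency parts of Theorems \ref{th1} and \ref{th2}}\label{suff}

Let $s>s(\beta,r)$, let $(f_j)$ be orthonormal in $H^s$, and let $\lambda\in\ell^\beta$. Write $\bu=\sum_{k\geq0}\bu_k$, where $\bu_0$ has frequencies $|\xi|<2$ and $\bu_k$ has frequencies $2^k\leq|\xi|<2^{k+1}$ for $k\geq1$. By Bessel's inequality, each $\bu_k$ is a smooth $\ell^2$-valued function, and
$$
|\bu_0|^2+|\partial_t\bu_0|^2\lesssim\|\lambda\|_\infty\leq\|\lambda\|_{\ell^\beta}.
$$

Let $k\geq1$ and $R=2^k$. Put $\mathbf v(x,t)=R^{-n/2}\bu_k(x/R,t/R^2)$. Then $|\mathbf v|^2=\rho_\gamma$ and $|\partial_t\mathbf v|^2=\rho_{\gamma'}$ for positive operators $\gamma,\gamma'$ on $L^2(\mathbb A)$. Up to a unitary dilation, each is obtained from
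$$
\sum_j\lambda_j\,(\langle\xi\rangle^s\widehat f_j)\otimes\overline{(\langle\xi\rangle^s\widehat f_j)}
$$
by multiplying on both sides by a function of size $O(R^{-s})$. The functions $\langle\xi\rangle^s\widehat f_j$ are orthogonal in $L^2$, with equal norms. Hence
$$
\|\gamma\|_{\Sch^\beta}+\|\gamma'\|_{\Sch^\beta}\lesssim R^{-2s}\|\lambda\|_{\ell^\beta}.
$$
Lemma \ref{mixed} extends to these operators by monotone convergence. With Lemma \ref{elem}(i), it gives
\begin{align*}
\Bigl\|\sup_{[0,1]}|\bu_k|+V^r_{[0,1]}\bu_k\Bigr\|^2_{L^2(B_1)}
&=\Bigl\|\sup_{[0,R^2]}|\mathbf v|+V^r_{[0,R^2]}\mathbf v\Bigr\|^2_{L^2(B_R)}\\
&\lesssim\|\rho_\gamma\|_{L^1(B_R;L^{r/2}(0,R^2))}+\|\rho_{\gamma'}\|_{L^1(B_R;L^{r/2}(0,R^2))}\\
&\lesssim2^{k(2s(\beta,r)-2s+\varepsilon)}\|\lambda\|_{\ell^\beta}.
\end{align*}
Take $\varepsilon<s-s(\beta,r)$ and sum the square roots over $k$. This proves \eqref{main}.

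The same bound shows that, for almost every $x\in B_1$, the series $\sum_k\bu_k(x,t)$ converges in $\ell^2$ uniformly for $t\in[0,1]$. Its sum is the representative of $\bu$ meant in the introduction, and it is continuous in $t$. The ball $B_1$ may be translated. Since $s(\beta,\infty)=\frac14+\frac{n-1}{2\beta'}$ for $\beta\leq2$, Theorem \ref{th2}(i) follows. \qed

\section{Proof of the necessity parts}\label{nec}

In each dimension $d$, fix a smooth $\phi\geq0$ with $\|\phi\|_2=1$, supported in $B^d(0,1/100)$. Put $\phi_{L,k}(\xi)=L^{d/2}\phi(L(\xi-k))$. For $|x-2tk|\leq10L$ and $|t|\leq L^2$,
\begin{equation}\label{packet}
E\phi_{L,k}(x,t)=e^{i(x\cdot k-t|k|^2)}b,\qquad |b|\approx L^{-d/2},\quad|\arg b|\leq\tfrac15 .
\end{equation}
If the centers $k$ are $L^{-1}$-separated, these functions have disjoint supports and are orthonormal.

\subsection{Counterexamples for $s<s(\beta,r)$}

Suppose that \eqref{main} holds. We first show that every positive finite-rank $\gamma$ on $L^2(\mathbb A)$ satisfies
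\begin{equation}\label{test}
\|\rho_\gamma\|_{L^1(B_R;L^{r/2}(0,R^2-1))}\lesssim R^{2s}\|\gamma\|_{\Sch^\beta}.
\end{equation}
The function $h(\xi)=(e^{-i|\xi|^2}-1)^{-1}$ is bounded on $\mathbb A$. Dilate $h\gamma\overline h$ to frequencies of size $R$, and diagonalize it in $H^s$. This produces an orthonormal system with $\|\lambda\|_{\ell^\beta}\lesssim R^{2s}\|\gamma\|_{\Sch^\beta}$. Its rescaled evolution $\mathbf v$ satisfies
$$
|\mathbf v(x,t+1)-\mathbf v(x,t)|^2=\rho_\gamma(x,t).
$$
Use the times $t_0,t_0+1,t_0+2,\dots$ in the definition of the variation, and average over $t_0\in(0,1)$. We obtain
$$
\|\rho_\gamma(x,\cdot)\|_{L^{r/2}(0,R^2-1)}\leq(V^r_{[0,R^2]}\mathbf v(x,\cdot))^2,
$$
and \eqref{test} follows from \eqref{main}. We test it on three operators.

\medskip\noindent\textbf{Example 1.}
Let $\gamma$ be the projection onto the span of the functions $\phi_{R^{1/2},1}(\xi_1)\,\phi_{R,k}(\xi')$, where $k\in R^{-1}\Z^{n-1}$ and $|k|\leq1/2$. Its rank is comparable to $R^{n-1}$. By \eqref{packet}, $\rho_\gamma\gtrsim R^{-1/2}$ when $x\in B_R$, $0\leq t\leq R$ and $|x_1-2t|\leq R^{1/2}$. Thus \eqref{test} gives $R^{n-1/2+1/r}\lesssim R^{2s+(n-1)/\beta}$. Hence
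$$
2s\geq\frac12+\frac1r+\frac{n-1}{\beta'} .
$$

\medskip\noindent\textbf{Example 2.}
Let $\gamma$ be the projection onto the span of the $\phi_{R,k}$, where $k\in R^{-1}\Z^n$ and $|k-e_1|\leq1/4$. Then $\rho_\gamma\gtrsim1$ on $B_R\times[0,R]$. Thus $R^{n+2/r}\lesssim R^{2s+n/\beta}$, and $2s\geq2/r+n/\beta'$.

\medskip\noindent\textbf{Example 3.}
With $k$ as in Example 2 and integers $0\leq m\leq R$, let
$$
f_{k,m}=e^{imR|\xi|^2}\phi_{R,k},\qquad\gamma=\sum_{k,m}f_{k,m}\otimes\overline{f_{k,m}} .
$$
Then $\rho_\gamma\gtrsim1$ on $B_R\times[0,R^2]$. Functions with different $k$ are orthogonal, and integration by parts gives $|\langle f_{k,m},f_{k,m'}\rangle|\lesssim(1+|m-m'|)^{-2}$. So $\|\gamma\|_{\Sch^\infty}\lesssim1$ and $\|\gamma\|_{\Sch^\beta}\lesssim R^{(n+1)/\beta}$. Hence $2s\geq4/r-1+(n+1)/\beta'$.

\medskip
This completes the proof of Theorem \ref{th1}. \qed

\subsection{Divergence}

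Fix $1\leq m\leq n$ and $\varepsilon>0$. We use the example of Dahlberg and Kenig \cite{DK} for $m=1$ and of Bourgain \cite{B} for $m\geq2$, in the form recorded in \cite[Section 2]{DKWZ}. For arbitrarily large $R$ there are $F\in L^2(\R^m)$ with $\|F\|_2=1$ and frequencies $|\xi|\approx R$, and $Y\subset B^m(0,1)$ with $|Y|\gtrsim1$, such that
$$
\sup_{0<t\leq1/R}|e^{it\Delta}F|\gtrsim R^{\frac m{2(m+1)}-\varepsilon}\quad\text{on }Y .
$$
As in \cite{DKWZ}, we take a tensor product in the remaining variables, but now with a whole orthonormal family. Let $f_{R,k}$ be the $H^s$-normalized function whose Fourier transform is a multiple of $\widehat F\otimes\phi_{1,k}$, where $k\in\Z^{n-m}$ and $|k|\leq R$. When $m=n$ there is just one function. Give each the weight $\lambda_{R,k}=R^{-(n-m)/\beta-\varepsilon}$. These weights have $\ell^\beta$ norm $O(R^{-\varepsilon})$. By \eqref{packet}, on $Y\times B^{n-m}(0,1)$,
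$$
\sup_{0<t\leq1/R}\sum_k\lambda_{R,k}|e^{it\Delta}f_{R,k}|^2\gtrsim R^{\frac m{m+1}+\frac{n-m}{\beta'}-2s-3\varepsilon}.
$$
Under \eqref{lower}, the exponent is positive for some $m$ and small $\varepsilon$.

Take the union of these systems over a rapidly increasing sequence of $R$. All the Fourier supports are disjoint, so the union is orthonormal in $H^s$, and its weights are in $\ell^\beta$. The terms of the density are nonnegative. Hence $\limsup_{t\downarrow0}\rho(x,t)=\infty$ at every point lying in infinitely many of the sets $Y\times B^{n-m}(0,1)$. These sets lie in a fixed ball and have measure bounded below, so such points form a set of positive measure. This proves Theorem \ref{th2}(ii). \qed

\subsection{Necessity in Theorem \ref{th3}}

Choose interior points $\xi_j\in U_j$. Let $k$ run over an $R^{-1}$-separated set of about $R^{n-1}$ small vectors orthogonal to $\xi_1-\xi_2$. Put $f_k=\phi_{R,\xi_1+k}$, $g_k=\phi_{R,\xi_2+k}$ and $\lambda_k=1$. The vector $\zeta(\xi_1+k,\xi_2+k)$ does not depend on $k$. By \eqref{packet}, the products $\overline{Ef_k}\,Eg_k$ therefore have nearly the same phase on a ball of radius comparable to $R$, and their sum has modulus $\gtrsim R^{-1}$ there. Thus \eqref{bil} implies
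$$
R^{-1+(n+1)/p}\lesssim R^{(n-1)/\beta}.
$$
Letting $R\to\infty$ gives \eqref{bilcond}. \qed

\end{document}
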